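\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}

\def\endproof{$\triangle$}
\def\P{{\mathbb P}}
\def\G{{\mathbb G}}
\def\Z{{\mathbb Z}}
\def\A{{\mathbb A}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\O{{\cal O}}
\def\spe{{\rm sp}}
\def\cl{{\rm cl}}

\begin{document}
\title{Characteristic classes in the Chow ring depend on the characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $G$ be a reductive group, not necessarily connected, over an
algebraically closed field $k$. The Chow-valued characteristic classes
of \'etale locally trivial $G$-bundles form a ring ${\cal C}(G)$, which
Totaro identified with the Chow ring $A^*BG$ of the classifying space
\cite{T1}. Edidin and Graham \cite{EG1} asked how this ring compares with
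the ring of topological characteristic classes. For connected $G$ they
showed that ${\cal C}(G)\otimes\Q$ is a ring of Weyl group invariants, as
is the integral ring of classes of Zariski locally trivial bundles. Neither
answer involves $k$, and one might hope for an equally uniform
description of ${\cal C}(G)$ itself.

We show that there is none. There are topological characteristic classes
which are algebraic in positive characteristic but not over $\C$, and there
are nonzero algebraic characteristic classes over $\C$ which become zero in
positive characteristic. The extra classes come from supersingular abelian
surfaces, and the obstruction to lifting them comes from $p$-adic Hodge
theory.

The basic example is the following. Fix a prime $p\geq 11$, invertible in
$k$, and a primitive $p$-th root of unity $\zeta$. Let
$\sigma=\mbox{diag}(1,\zeta,\ldots,\zeta^{p-1})$, and let $\tau$ be the
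cyclic permutation matrix with $\sigma\tau=\zeta\tau\sigma$. Put
$\Delta=\F_p^4$. For $a\in\Delta$ and $1\leq i<j\leq 4$ set
$\rho_{ij}(a)=\sigma^{a_i}\tau^{a_j}$. Let $\Gamma\subset GL(p)^6$ be
generated by the scalar torus $T=\G_m^6$ and the elements
$(\rho_{ij}(a))_{i<j}$. It is a central extension
$$1\rightarrow T\rightarrow\Gamma\rightarrow\Delta\rightarrow 1 .$$
Restriction maps $A^*B\Gamma$ to $S(\hat T)=\Z[t_{ij}]$. Put $m=6p-8$, and
for $c\in A^mB\Gamma$ let $\kappa(c)$ be the coefficient in $c|_T$ of the
monomial
$$\mu=(t_{12}t_{34})^{p-2}\,(t_{13}t_{14}t_{23}t_{24})^{p-1}.$$

\begin{thm}\label{t.main}
$(a)$ If $k$ has characteristic $0$, the image of
$\kappa:A^mB\Gamma\rightarrow\Z$ is $p^3\Z$.

$(b)$ If $k$ has positive characteristic $\ell\neq p$, the image of
$\kappa$ is $p^2\Z$.
\end{thm}

Thus the set of polynomials in $S(\hat T)$ which come from characteristic
classes of $\Gamma$-bundles depends on the characteristic. We deduce
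analogous results for finite groups and for connected groups. For a prime
$\ell\neq p$, write
$\spe:A^*BG_{\C}\rightarrow A^*BG_{\bar\F_\ell}$ for the specialization
map. Let $H\subset\Gamma$ be the common kernel of the six characters
$\det^{p^4}$. This is a group of order $p^{34}$, and as an abstract group
it does not depend on $k$.

\begin{thm}\label{t.finite}
Let $\ell\neq p$ be any prime.

$(a)$ Some class in $H^{2m}(H,\Z)$ is algebraic over $\bar\F_\ell$, but is
not algebraic over any algebraically closed field of characteristic $0$.

$(b)$ For the group $H\times\Z/p^4$, the map $\spe$ is neither injective
nor surjective.
\end{thm}

\begin{thm}\label{t.conn}
There is a connected reductive group $G$, the quotient of a power of
$GL(p)$ by a finite central subgroup, with the following properties for
every prime $\ell\neq p$.

$(a)$ Some class in $H^*(BG,\F_p)$ is algebraic over $\bar\F_\ell$ but not
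over $\C$.

$(b)$ For the semisimple group $[G,G]$, the map $\spe$ is not surjective.
\end{thm}

The proof also yields a restriction on the torsion cohomology of arbitrary
complex surfaces. It fails in every positive characteristic $\ell\neq p$.

\begin{cor}\label{c.surf}
Let $X$ be a smooth complex projective surface, $p\geq 11$, and
$x_1,\ldots,x_4\in H^1(X,\F_p)$. If all the products $x_ix_j$ are classes
of divisors, then $x_1x_2x_3x_4=0$.
\end{cor}

{\bf Discussion.} Brokemper \cite{Br} studied the specialization map for
finite groups of Lie type. He asked whether, for every finite group, it
becomes injective or even bijective once the residue characteristic is
inverted. Theorem \ref{t.finite}(b) answers both questions negatively,
since inverting $\ell$ does not change the Chow groups of a $p$-group in
positive degrees. Totaro \cite{T3} showed that $A^*BG$ can grow when an
algebraically closed field is extended to a function field. That is a
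different phenomenon: by Suslin's rigidity theorem, $A^*BG/p$ does not
change under extensions of algebraically closed fields in which $p$ is
invertible.

Non-algebraic classes on $BG$ go back to Atiyah and Hirzebruch \cite{AH}.
The usual way to detect them is by cohomology operations; see \cite{Ba}
for recent results on the image of $A^*BG$ in $S(\hat T)$. Such arguments
apply in every characteristic other than $p$, so they cannot detect the
classes found here.

The use of $p$-adic Hodge theory to bound mod $p$ cycles is due to Bloch
and Esnault \cite{BE}, and was extended by Farb, Kisin and Wolfson
\cite{FKW}. They work with varieties of good reduction. We have to rule out
all surfaces in a given variety, with no control over their reduction, and
for this we use Scholze's primitive comparison theorem \cite{S1}. The idea
of killing a mod $p$ class by making it come from the topological space of
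an adic space is also Scholze's \cite{S2}. Lemma \ref{l.field} below is a
mod $p$ version of a bound on the rank of the geometric Sen operator of Pan
\cite{Pan}. The passage to connected groups uses localization in the style
of Quillen \cite{Q}.

Several things are not proved here. We do not treat the primes $p\leq 7$.
Our results concern $A^*BG$ together with its natural maps, and we do not
claim that the rings are abstractly non-isomorphic. We do not know whether
the image of $A^*BG$ in $S(\hat T)$ can depend on the characteristic when
$G$ is connected. Finally, the examples do not decide Totaro's conjecture
relating $A^*BG$ to complex cobordism \cite{T1}, because we have not checked
its hypothesis that the cobordism of $BG$ is even.

{\bf Examples.} The group $\Delta$ acts on $Y=(\P^{p-1})^6$ through the
$\rho_{ij}$. Let $h_{ij}$ be the hyperplane classes. By Theorem
\ref{t.main} and the proof of Lemma \ref{l.kappa}, every $\Delta$-invariant
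surface $S\subset Y$ in characteristic $0$ has
$h_{12}h_{34}\cdot S\equiv 0\pmod{p^3}$. In each characteristic
$\ell\neq p$, some invariant surface violates this congruence.

Similarly, let $X$ be the product of the six Severi--Brauer varieties of
the degree $p$ symbol algebras $(z_i,z_j)$ over $k(z_1,\ldots,z_4)$. It is
the generic fiber of $(Y\times\A^4)/\Delta\rightarrow\A^4/\Delta$, so
$A^*_\Delta Y$ surjects onto $A^*X$. Hence the degrees of $h_{12}h_{34}$ on
the $2$-cycles of $X$ form the group $p^3\Z$ in characteristic $0$, and the
group $p^2\Z$ in characteristic $\ell$.

\medskip

{\bf Remark on the proof.} With rational coefficients, Corollary
\ref{c.surf} is Hodge theory. If the $x_ix_j$ have type $(1,1)$, the
holomorphic parts $\omega_i$ of the $x_i$ satisfy
$\omega_i\wedge\omega_j=0$, and so $x_1x_2x_3x_4$ has no component of type
$(2,2)$. We imitate this argument at each point of a $p$-adic analytic
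surface. The imitation is accurate modulo $p^{1/2}$, and it loses a factor
of about $p^{p/(p-1)^2}$ for each of the four classes. The bound $p\geq 11$
ensures that $4p/(p-1)^2<1/2$.

\medskip

{\bf Notation:} Equivariant Chow groups are those of \cite{EG2}.
Cohomology is \'etale cohomology, with coefficients in $\F_p$ unless others
are shown, and $\cl$ is the cycle class map. We trivialize Tate twists by a
choice of roots of unity. The coordinates on $\Delta$ are classes
$x_i\in H^1(\Delta,\F_p)$, and we keep these names for their pullbacks to
the base of any $\Delta$-torsor.

All our groups are defined over the Witt ring of $\bar\F_\ell$, and we
identify $\C$ with the algebraic closure of its fraction field. Then $\spe$
is obtained by applying \cite[\S 20.3]{F} to smooth approximations of $BG$.
It is a ring homomorphism which commutes with restrictions, transfers and
Chern classes. Specialization also identifies $H^*(BG,\F_p)$ over the two
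fields \cite{FP}, compatibly with cycle classes. So the classes which are
algebraic over $\C$ are those of the form $\cl(\spe\,c)$.

\paragraph{A product of projective spaces}
In this section $k$ is any algebraically closed field of characteristic
other than $p$. We express $\kappa$ through intersection numbers on the
quotient $q:Y\rightarrow\bar Y=Y/\Delta$, which has dimension $m+2$. Let
$\Sigma\subset Y$ be the set of points with nontrivial stabilizer. Put
$\bar\Sigma=q(\Sigma)$, and let $j:U\rightarrow\bar Y$ be its complement.

\begin{lemma}\label{l.fixed}
Let $Y_\alpha$ be a connected component of $\Sigma$. The elements of
$\Delta$ preserving $Y_\alpha$ form a group $\Delta_\alpha$ of order $p$,
which acts trivially on $Y_\alpha$.
\end{lemma}
Proof: For $a\neq 0$, the components of the fixed locus $Y^a$ are products
of projectivized eigenspaces of the $\rho_{ij}(a)$. We have
$$\rho_{ij}(a)\rho_{ij}(b)=\zeta^{a_ib_j-a_jb_i}\rho_{ij}(b)\rho_{ij}(a).$$
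So $b$ permutes these components, and it preserves one of them exactly
when all the $a_ib_j-a_jb_i$ vanish, that is, when $b$ is a multiple of
$a$. In particular, distinct subgroups of order $p$ have disjoint fixed
loci. \endproof

It follows that $q$ maps each $Y_\alpha$ isomorphically onto a component of
$\bar\Sigma$.

\begin{lemma}\label{l.descent}
The bundle $\O_{ij}(p)$ on $Y$ descends to a line bundle $L_{ij}$ on
$\bar Y$. The class $c_1(L_{ij})\in H^2(\bar Y)$ vanishes on $\bar\Sigma$,
and it pulls back to $\pm x_ix_j$ on the stack $[Y/\Delta]$.
\end{lemma}
Proof: The pairs $(a,\zeta^r\rho_{ij}(a))$ form a central extension
$\tilde\Delta$ of $\Delta$ by $\mu_p$. It has exponent $p$, and its class is
$\pm x_ix_j$. It acts on $\O_{ij}(1)$, with $\mu_p$ acting faithfully. Hence
$\Delta$ acts on $\O_{ij}(p)$, and stabilizers act trivially on the fibers,
so the bundle descends. Its restriction to each $Y_\alpha$ is a $p$-th
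power, which gives the vanishing. Finally,
$[Y/\tilde\Delta]\rightarrow[Y/\Delta]$ is the gerbe of $p$-th roots of
$L_{ij}$, and the class of this gerbe is $c_1(L_{ij})$. \endproof

By the lemma, $c_1(L_{ij})$ lifts to a class
$u_{ij}\in H^2_c(U)=H^2(\bar Y,j_!\F_p)$. Define
$$v=u_{12}u_{34}\in H^4_c(U).$$
The product of two compactly supported classes depends only on their images
in $H^*(U)$. So, up to sign, $v$ is the product of any two compactly
supported lifts of $x_1x_2$ and $x_3x_4$.

The variety $(k^p-0)^6$ is open in a representation of $\Gamma$, and its
quotient by $T$ is $Y$. This gives a map $[Y/\Delta]\rightarrow B\Gamma$,
and the pullback $A^*B\Gamma\rightarrow A^*_\Delta Y$, $c\mapsto c_Y$, is
surjective. Forgetting the action of $\Delta$ amounts to restricting to $T$
and replacing $t_{ij}$ by $h_{ij}$. Therefore
$$\kappa(c)=\deg(h_{12}h_{34}\cdot c_Y).$$
Define a linear form $\Phi:H^{2m}(B\Gamma)\rightarrow\F_p$ by
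$\Phi(\xi)=\langle\xi|_U,v\rangle$, where the brackets denote Poincar\'e
duality on $U$.

\begin{lemma}\label{l.kappa}
$(a)$ For $c\in A^mB\Gamma$, the integer $\kappa(c)$ is divisible by $p^2$,
and $\kappa(c)/p^2\equiv\Phi(\cl\,c)\pmod p$.

$(b)$ If $L_{12}\cdot L_{34}\cdot Z\equiv 0\pmod p$ for every irreducible
surface $Z\subset\bar Y$ meeting $U$, then $\kappa$ takes values in
$p^3\Z$.
\end{lemma}
Proof: By the localization sequence, $A^m_\Delta Y$ is generated by classes
coming from $\Sigma$ and by the classes of the reduced surfaces
$S=q^{-1}(Z)$, with $Z$ as in (b). A class of the first kind restricts to
zero on $U$. Its degree against $h_{12}h_{34}$ is divisible by $p^3$,
because $\Delta$ permutes the components of $\Sigma$ in orbits of length
$p^3$. For a class of the second kind, $S\rightarrow Z$ has degree $p^4$,
so
$$h_{12}h_{34}\cdot S=p^2\,(L_{12}\cdot L_{34}\cdot Z).$$
Modulo $p$, the number $L_{12}\cdot L_{34}\cdot Z$ is the integral of $v$
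over $Z\cap U$. Both statements follow. \endproof

\paragraph{Supersingular surfaces}
Classes with $\kappa(c)\not\equiv 0\pmod{p^3}$ arise from surfaces which
violate Corollary \ref{c.surf}.

\begin{prop}\label{p.supply}
Let $X$ be a smooth connected projective surface over $k$, and let
$x_1,\ldots,x_4\in H^1(X)$ be such that all the $x_ix_j$ are classes of
divisors. Then there is a class $c\in A^mB\Gamma$ with
$$\kappa(c)/p^2\equiv\pm\int_Xx_1x_2x_3x_4\pmod p.$$
\end{prop}
Proof: The $x_i$ define a $\Delta$-torsor $P\rightarrow X$. The associated
bundle with fiber $Y$ is a product of Severi--Brauer schemes, whose Brauer
classes are the images of the $\pm x_ix_j$. These images are zero, so the
bundle has a rational section. After blowing up $X$, which does not change
the integral, we may assume that it has a section. We obtain an equivariant
map $f:P\rightarrow Y$, inducing $\bar f:X\rightarrow\bar Y$. Choose $c$
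with $c_Y=f_*[P]$. Since $P\rightarrow X$ has degree $p^4$,
$$\kappa(c)=p^2\,(\bar f^*L_{12}\cdot\bar f^*L_{34}).$$
The map $\bar f$ factors through $[Y/\Delta]$, so Lemma \ref{l.descent}
completes the proof. \endproof

Suppose that $k$ has characteristic $\ell>0$, and let $X$ be the square of
a supersingular elliptic curve. Its N\'eron--Severi group is free of rank
$6$, so the injection $\mbox{Pic}(X)/p\rightarrow H^2(X)$ is bijective. The
ring $H^*(X)$ is the exterior algebra on $H^1(X)=\F_p^4$. Applying the
proposition to a basis of $H^1(X)$ gives the following.

\begin{lemma}\label{l.phi}
If $k$ has positive characteristic, there is a class
$\phi\in A^mB\Gamma$ with $\kappa(\phi)\not\equiv 0\pmod{p^3}$. \endproof
\end{lemma}

The next three sections show that no such class exists in characteristic
$0$.

\paragraph{Symbols over valued fields}
Let $\C_p$ be the completed algebraic closure of $\Q_p$. Fix
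$\varpi,\pi\in\C_p$ with
$$\varpi^2=p,\qquad |\pi|=|p|^{3/25}.$$
Let $F\supset\C_p$ be a field, complete for an absolute value extending
that of $\C_p$. Write $\O_F$ for its valuation ring, $G_F$ for its absolute
Galois group, and $\hat{\bar F}$ for its completed algebraic closure. We use
two known results.

The Merkurjev--Suslin theorem \cite{MS} says that the norm residue map
$K_2F/p\rightarrow H^2(F,\mu_p^{\otimes 2})$ is an isomorphism.

Ax's lemma \cite{Ax} says that if $b\in\bar F$ and $|\gamma b-b|\leq 1$ for
all $\gamma\in G_F$, then there is an $a\in F$ with
$|b-a|\leq|p|^{-p/(p-1)^2}$. For $p\geq 11$ we have
$p/(p-1)^2\leq 11/100<3/25$.

\begin{lemma}\label{l.field}
Let $x_1,\ldots,x_4:G_F\rightarrow\F_p$ be continuous homomorphisms with
$x_ix_j=0$ in $H^2(F,\F_p)$ for all $i,j$. Then there is a hyperplane
$N\subset F^4$ with the following property. For each $a\in N\cap\O_F^4$
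there is a $b\in\bar F$ such that $|b|<1$ and
$$\Big|\gamma b-b-\pi\sum a_ix_i(\gamma)\Big|<|\varpi|
\qquad\mbox{for all }\gamma\in G_F.$$
(Here $x_i(\gamma)$ is lifted arbitrarily to $\Z$.)
\end{lemma}
Proof: Fix a compatible system $\epsilon$ of primitive $p$-power roots of
unity in $\C_p$. Each $f\in F^*$ then has a Kummer character
$\chi_f:G_F\rightarrow\Z_p$, and $\chi_{fg}=\chi_f+\chi_g$. Let $[f]$ be the
class of $\chi_f$ in the $F$-vector space
$M=H^1_{\rm cont}(G_F,\hat{\bar F})$.

Step 1: For $f\neq 0,1$ we have $f\,[f]+(1-f)\,[1-f]=0$.

Let $B$ be the quotient of Fontaine's ring $B^+_{dR}(\hat{\bar F})$ by the
square of its maximal ideal \cite{Fo}. A compatible system of $p$-power
roots of $f$ has a Teichm\"uller lift $\tilde f\in B$, which maps to $f$ in
the residue field $\hat{\bar F}$. The maximal ideal of $B$ is the free
$\hat{\bar F}$-module on the $G_F$-invariant element $t=\tilde\epsilon-1$.
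We have
$$\gamma\tilde f=\tilde f\,\tilde\epsilon^{\,\chi_f(\gamma)}
=\tilde f+f\chi_f(\gamma)\,t .$$
Put $g=1-f$. Then $\tilde f+\tilde g-1=bt$ for some $b\in\hat{\bar F}$, and
applying $\gamma$ gives $\gamma b-b=f\chi_f(\gamma)+g\chi_g(\gamma)$.

Step 2: By Step 1 and Matsumoto's theorem,
$\{f,g\}\mapsto[f]\wedge[g]$ defines a homomorphism
$K_2F\rightarrow\Lambda^2_FM$. Choose $f_i\in F^*$ with
$x_i\equiv\chi_{f_i}\pmod p$. By the Merkurjev--Suslin theorem, each
$\{f_i,f_j\}$ is $p$ times a finite sum of symbols $\{g,h\}$. Let
$M_0\subset M$ be the $\O_F$-module generated by the $[f_i]$ and by all the
$[g]$ and $[h]$ which occur. It is finitely generated and torsion-free,
hence free, and
$$[f_i]\wedge[f_j]\in p\,\Lambda^2M_0 .$$
So all the $2\times 2$ minors of the map $\O_F^4\rightarrow M_0$,
$a\mapsto\sum a_i[f_i]$, are divisible by $p$. Let
$d_1\mid d_2\mid d_3\mid d_4$ be its elementary divisors, with zeros
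allowed. Then $p$ divides $d_1d_2$, so $\varpi$ divides $d_2$. Therefore a
direct summand of $\O_F^4$ of rank $3$ maps into $\varpi M_0$. Let $N$ be
its span.

Step 3: Let $a\in N\cap\O_F^4$. By Step 2 there are a continuous
homomorphism $\eta:G_F\rightarrow\O_F$ and an element $b_0\in\hat{\bar F}$
with
$$\sum a_i\chi_{f_i}(\gamma)=\varpi\eta(\gamma)+\gamma b_0-b_0 .$$
Choose $b_1\in\bar F$ with $|b_1-b_0|\leq|\varpi|$. Then
$|\gamma b_1-b_1-\sum a_ix_i(\gamma)|\leq|\varpi|$, and in particular
$|\gamma b_1-b_1|\leq 1$. By Ax's lemma, after subtracting an element of
$F$ from $b_1$ we may assume that $|\pi b_1|<1$. Take $b=\pi b_1$.
\endproof

\paragraph{A de Rham representative}
We now represent $v$ by a section of a complex of sheaves to which Lemma
\ref{l.field} can be applied.

Let $R$ be an $\F_p$-algebra, $s\in R$, and $n\leq 4$. Let $K_n=K_n(R,s)$ be
the complex of polynomial differential forms over $R$ in $y_1,\ldots,y_4$ of
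weight at most $n$, where each $y_i$ and each $dy_i$ has weight one. Let
$a\in\Delta$ act by $y_i\mapsto y_i+sa_i$. Since $n<p$, contraction with the
Euler vector field shows that the inclusion $R\rightarrow K_n$ is a homotopy
equivalence of complexes of $R$-modules.

For a component $Y_\alpha$ of $\Sigma$, let $J_\alpha\subset K_n$ be the
subcomplex of forms which pull back to zero on the line spanned by
$\Delta_\alpha$. It is stable under $\Delta_\alpha$, and it contains all
forms of degree at least $2$. Choose linear coordinates in which
$\Delta_\alpha$ moves only $y_4$. Then $J_\alpha$ consists of the forms of
positive weight in the first three variables. The Euler vector field in
those variables gives a $\Delta_\alpha$-equivariant contraction of
$J_\alpha$.

Choose one component $Y_\alpha$ in each $\Delta$-orbit. Let ${\cal D}_n$ be
the subcomplex of the constant complex of sheaves $K_n$ on $Y$ whose stalks
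are $K_n$ off $\Sigma$ and $aJ_\alpha$ on $aY_\alpha$, for $a\in\Delta$. It
is $\Delta$-equivariant. Define a complex of \'etale sheaves on $\bar Y$ by
$${\cal K}_n(R,s)=(q_*{\cal D}_n)^\Delta .$$
On $U$, this is the locally constant complex associated to $K_n$ and the
torsor $q$. On $q(Y_\alpha)$, it is the constant complex
$J_\alpha^{\Delta_\alpha}$, which is contractible. Hence
$j_!R\rightarrow{\cal K}_n(R,s)$ is a homotopy equivalence on every stalk.
Each form of degree at least $2$ with constant coefficients is a closed
global section of this complex, and so defines a class in $H^*_c(U,R)$.

\begin{lemma}\label{l.omega}
The section $\omega=dy_1dy_2dy_3dy_4$ of ${\cal K}_4(R,s)$ has class
$\pm s^4v$ in $H^4_c(U,R)$.
\end{lemma}
Proof: Suppose first that $R=\F_p$ and $s=1$. The form $dy_i$ represents
$\pm x_i\in H^1(\Delta,\F_p)$, and the wedge product of forms induces the
cup product. So $dy_1dy_2$ and $dy_3dy_4$, viewed as sections of
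${\cal K}_2$, define compactly supported lifts of $\pm x_1x_2$ and
$\pm x_3x_4$. The product
${\cal K}_2\otimes{\cal K}_2\rightarrow{\cal K}_4$ then shows that $\omega$
has class $\pm v$.

In general, the substitution $y_i\mapsto sy_i$ defines an equivariant map
$K_4(R,s)\rightarrow K_4(\F_p,1)\otimes R$. It preserves the $J_\alpha$, is
the identity on $R$, and sends $\omega$ to $s^4\omega$. \endproof

\paragraph{Surfaces in characteristic zero}

\begin{prop}\label{p.vanish}
If $k$ has characteristic $0$, then
$L_{12}\cdot L_{34}\cdot Z\equiv 0\pmod p$ for every irreducible surface
$Z\subset\bar Y$ meeting $U$.
\end{prop}

The surface $Z$ is defined over a countable algebraically closed field, so
we may assume that $k=\C_p$. Let $X$ be the adic space associated to a
projective resolution of $Z$, and let $\nu:X_{et}\rightarrow|X|$ be the map
from its \'etale site to its underlying topological space. Put
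$R=\O_{\C_p}/\varpi$, and let $\mathfrak m$ be the maximal ideal of
$\O_{\C_p}$. A module is almost zero if it is killed by $\mathfrak m$. We
need the following facts.

\begin{enumerate}
\item[(i)] Abelian sheaves on $|X|$ have no cohomology in degrees greater
than $2$ \cite[2.5.8]{JP}.

\item[(ii)] For an \'etale sheaf $\cal G$ and a point $z$, the stalk
$(\nu_*{\cal G})_z$ is the group of sections of $\cal G$ over the set of
generizations of $z$. In particular, if $z$ lies in a Zariski closed
subspace, this stalk depends only on the restriction of $\cal G$ to that
subspace. Also, finite \'etale covers of shrinking open neighborhoods of
$z$ correspond, in the limit, to finite \'etale algebras over the completed
residue field of $z$ \cite[\S\S 2.3, 2.4]{Hu}.

\item[(iii)] The groups $H^i(X_{et},\F_p)$ agree with those of the algebraic
surface \cite[\S 3.7]{Hu}. The maps
$H^i(X_{et},\F_p)\otimes\O_{\C_p}/p\rightarrow H^i(X_{et},\O_X^+/p)$ have
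almost zero kernel and cokernel \cite[Theorem 5.1]{S1}.
\end{enumerate}

The last statement remains true with $p$ replaced by $\varpi$. Indeed, let
$\cal Q$ be the quotient of $\O_X^+$ by the constant sheaf $\O_{\C_p}$. Then
(iii) says that $p$ acts on $H^*(X_{et},{\cal Q})$ as an almost isomorphism,
and so its square root $\varpi$ does too. Thus
\begin{equation}\label{e.prim}
R=H^4(X_{et},R)\rightarrow H^4(X_{et},\O_X^+/\varpi)
\quad\mbox{has almost zero kernel.}
\end{equation}

Pull back ${\cal K}_4(R,\pi)$ to $X_{et}$ and tensor it over $R$ with
$\O_X^+/\varpi$. Call the resulting complex $\cal F$. It is a resolution of
$j_!(\O_X^+/\varpi)$, where $j$ now denotes the inclusion of the preimage
of $U$. We apply $\nu_*$ to $\cal F$ term by term.

\begin{lemma}\label{l.local}
The complex $\nu_*{\cal F}$ is exact in degrees at least $2$.
\end{lemma}
Proof: We check this at a point $z\in|X|$. Over the preimage of
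$\bar\Sigma$ the complex $\cal F$ is contractible. So if $z$ lies there, the
stalk of $\nu_*{\cal F}$ at $z$ is acyclic by (ii).

Suppose that $z$ lies over $U$. Let $F$ be its completed residue field, and
let $F^+\subset\O_F$ be the valuation ring defined by $z$. The
$\Delta$-torsor on $U$ gives characters $x_i$ of $G_F$. By Lemma
\ref{l.descent}, each $x_ix_j$ is the first Chern class of a line bundle on
$\mbox{Spec}\,F$, hence is zero. Let $N$ be the hyperplane given by Lemma
\ref{l.field}. We can scale its equation so that the coefficients lie in
$F^+$ and one of them is $1$. After renumbering the coordinates, $N$
therefore contains vectors $e_r+\lambda_re_4$ with $\lambda_r\in F^+$, for
$r=1,2,3$. Let $b_r$ be the corresponding elements of $\bar F$.

Let $F'/F$ be a finite Galois extension which contains the $b_r$ and splits
the torsor. By (ii), it extends to a finite \'etale Galois cover
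$W'\rightarrow W$ of a neighborhood of $z$, with the same Galois group,
which also splits the torsor. After shrinking $W$, we can approximate
$\lambda_r$ by a function $\alpha_r\in\O^+(W)$, and $b_r$ by a function
$\beta_r\in\O(W')$, so closely that the strict inequalities of Lemma
\ref{l.field} still hold in $F'$. It follows that
$$|\beta_r|\leq 1,\qquad
|\gamma\beta_r-\beta_r-\pi(x_r(\gamma)+\alpha_rx_4(\gamma))|\leq|\varpi|$$
at every point of $W'$ above $z$, for all $\gamma$ in the Galois group.
These conditions are open and $W'\rightarrow W$ is a closed map. So, after
shrinking $W$ again, they hold on all of $W'$.

On $W'$, the complex $\cal F$ consists of the forms of weight at most $4$ in
the $y_i$ with coefficients in $\O^+/\varpi$. The Galois group acts on the
coefficients, and by $\gamma y_i=y_i+\pi x_i(\gamma)$. By the inequalities,
the three affine functions
$$w_r=y_r+\alpha_ry_4-\beta_r$$
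are Galois invariant. Use $w_1,w_2,w_3,y_4$ as coordinates. The Galois group
fixes the $w_r$ and moves $y_4$ by constants, so it commutes with
contraction by the Euler vector field in the $w_r$. This contraction
therefore descends to $W$. It shows that ${\cal F}|_W$ is homotopy
equivalent to the subcomplex of forms in $y_4$ alone. That subcomplex is
concentrated in degrees $0$ and $1$, and $\nu_*$ preserves homotopy
equivalences. \endproof

Proof of Proposition \ref{p.vanish}: By Lemma \ref{l.local} and (i), the
hypercohomology group ${\mathbb H}^4(|X|,\nu_*{\cal F})$ is zero. The form
$\omega$ is a closed global section of $\nu_*{\cal F}$ of degree $4$. Its
class in
$${\mathbb H}^4(X_{et},{\cal F})=H^4(X_{et},j_!(\O_X^+/\varpi))$$
comes from that group, so it vanishes. By Lemma \ref{l.omega}, the image of
$\pi^4v$ in $H^4(X_{et},\O_X^+/\varpi)$ is therefore zero.

The image of $v$ in $H^4(X_{et},\F_p)=\F_p$ is
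$L_{12}\cdot L_{34}\cdot Z$. If this were nonzero, (\ref{e.prim}) would give
$\pi^4\mathfrak m\subset\varpi\O_{\C_p}$. That is impossible, because
$\pi^4$ has valuation $12/25$ and $\varpi$ has valuation $1/2$. \endproof

\paragraph{Proof of Theorems \ref{t.main} and \ref{t.finite}}
The preimage in $\Gamma$ of a subgroup of $\Delta$ of order $p$ is
isomorphic to $T\times\Z/p$, so the monomial $\mu$ extends to it. As $T$ is
central, the transfer of this class to $\Gamma$ restricts to $p^3\mu$ on
$T$. Thus the image of $\kappa$ always contains $p^3\Z$, and by Lemma
\ref{l.kappa}(a) it is contained in $p^2\Z$. Part (a) of Theorem
\ref{t.main} now follows from Lemma \ref{l.kappa}(b) and Proposition
\ref{p.vanish}. Part (b) follows from Lemma \ref{l.phi}. Corollary
\ref{c.surf} follows from part (a) and Proposition \ref{p.supply}.

We turn to Theorem \ref{t.finite}. Since $\sigma$ and $\tau$ have
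determinant $1$, the group $H$ is an extension of $\Delta$ by the central
subgroup $Z_0=\mu_{p^5}^6$, and $\Gamma/H\cong\G_m^6$. Hence $A^*BH$ is the
quotient of $A^*B\Gamma$ by the six classes $p^4c_1(\det)$. In particular,
\begin{equation}\label{e.H}
A^*BH/p^4=A^*B\Gamma/p^4 .
\end{equation}
The group $A^mBZ_0=S^m(\hat T)/p^5$ injects into $H^{2m}(Z_0,\Z)$. Under
this injection, the $t_{ij}$ become the classes of the coordinate
characters of $Z_0\cong(\Z/p^5)^6$, up to a common unit. So we can tell
whether $p^3$ divides $\kappa(c)$ from the class of $c|_H$ in
$H^{2m}(H,\Z)$, by a test which does not depend on $k$. Every class which is
algebraic in characteristic $0$ passes this test, and the class of
$\phi|_H$ fails it. This proves (a).

By \cite[Lemma 2.12]{T2},
$$A^*B(H\times\Z/p^4)=(A^*BH)[s]/(p^4s).$$
The coefficient of $s^0$ shows that $\spe$ is not surjective, by (a). To see
that it is not injective, regard the polynomial $\phi|_T$ as a class on $BT$
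over $\C$, and let $\psi\in A^mB\Gamma_{\C}$ be its transfer. Then
$$\spe(\psi)=p^4\phi,\qquad\kappa(\psi)=p^4\kappa(\phi)\not\equiv 0\pmod{p^7}.$$
By Theorem \ref{t.main}(a), $\psi$ is not divisible by $p^4$ in
$A^mB\Gamma_{\C}$. So by (\ref{e.H}), the class $\psi|_H\cdot s$ is nonzero
over $\C$ and specializes to zero. This proves (b). \endproof

\paragraph{Connected groups}
We construct a connected group in which $\Gamma$ is a direct factor of a
centralizer, and then localize.

Let $\Theta_0=\F_p^3$ and $V_0=\Theta_0\oplus\Delta$. For a linear form $f$
on $V_0$, write $\bar f$ for its restriction to $\Theta_0$. Let $\Pi$ be the
set of ordered pairs $(f,g)$ of linear forms on $V_0$ such that $\bar f$ and
$\bar g$ are linearly independent. Define
$$\lambda:\Z^\Pi\rightarrow\Lambda^2V_0^*,\qquad(f,g)\mapsto f\wedge g,$$
and let $M=\lambda^{-1}(\Lambda^2\Delta^*)$. This lattice contains
$p\Z^\Pi$. It surjects onto $\Lambda^2\Delta^*$, because
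$$x_i\wedge x_j=(f+x_i)\wedge(g+x_j)-(f+x_i)\wedge g-f\wedge(g+x_j)+f\wedge g .$$
View $M$ as a group of characters of the center $\G_m^\Pi$ of $GL(p)^\Pi$,
and let $G$ be the quotient of $GL(p)^\Pi$ by their common kernel, which is
a subgroup of $\mu_p^\Pi$. The center of $G$ is a torus $Z_G$ with character
group $M$, and $G/Z_G=PGL(p)^\Pi$.

Embed $E=(\F_p^2)^\Pi$ in $PGL(p)^\Pi$, using
$(u,u')\mapsto\sigma^u\tau^{u'}$ in each factor. Embed $V_0$ in $E$ by
$w\mapsto(f(w),g(w))_{(f,g)\in\Pi}$. Let $C$ be the preimage of $V_0$ in
$G$.

\begin{lemma}\label{l.cent}
There is an isomorphism $C\cong\Gamma\times\Theta\times T'$, where $T'$ is a
torus and $\Theta\cong\F_p^3$, such that $C$ is the centralizer of $\Theta$
in $G$.
\end{lemma}
Proof: The group $C$ is a central extension of $V_0$ by $Z_G$. Its
commutator pairing, followed by a character $\chi\in M$, is
$\zeta^{\lambda(\chi)}$. Over $k$, and also over the Witt ring of
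$\bar\F_\ell$, the points of $Z_G$ form a $p$-divisible group. So the
extension is determined by this pairing.

Since $M$ has rank $n>6$ and $SL(n,\Z)\rightarrow SL(n,\F_p)$ is
surjective, $M$ has a basis whose first six members map to the
$x_i\wedge x_j$ and whose other members map to zero. This gives the
isomorphism, with $\Theta$ mapping onto $\Theta_0$.

Clearly $C$ centralizes $\Theta$. Conversely, $\Theta_0$ projects onto each
factor $\F_p^2$ of $E$, and that group is its own centralizer in $PGL(p)$.
So an element which centralizes $\Theta$ maps to some
$(u_{fg},u'_{fg})\in E$. It satisfies
$$\sum n_{fg}\,(u_{fg}\,\bar g-u'_{fg}\,\bar f)=0
\qquad\mbox{for all }(n_{fg})\in M.$$
Taking the element $(f,g)+(g,f)$ of $M$ gives $u'_{fg}=u_{gf}$. Taking
$(f,g)+(f,h)-(f,g+h)$, with $\bar f,\bar g,\bar h$ independent, gives
$$u_{fg}=u_{fh},\qquad u'_{fg}+u'_{fh}=u'_{f,g+h}.$$
Since $\Theta_0^*$ is not the union of two planes, $u_{fg}$ depends only on
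$f$; call it $u(f)$. Then $u'_{fg}=u(g)$, and $u(g+h)=u(g)+u(h)$ whenever
$\bar g$ and $\bar h$ are independent.

For any $h\in V_0^*$, put $\tilde u(h)=u(g+h)-u(g)$, where
$\bar g\notin\langle\bar h\rangle$. If
$\bar g'\notin\langle\bar g,\bar h\rangle$, then expanding $u(g+g'+h)$ in
two ways shows that $g$ and $g'$ give the same value. Any two choices of $g$
admit a common such $g'$, so $\tilde u$ is well defined, and it extends $u$.
Choosing $\bar g\notin\langle\bar h,\bar h'\rangle$ shows that
$\tilde u(h+h')=\tilde u(h)+\tilde u(h')$. Thus $\tilde u$ is evaluation at a
vector of $V_0$, and our element lies in $C$. \endproof

Let $V$ be a faithful representation of $G$, defined over the Witt ring, and
let $V=\bigoplus V_\chi$ be its decomposition under $\Theta$. Each $V_\chi$
is a representation of $C$. From now on $k=\bar\F_\ell$.

\begin{lemma}\label{l.loc}
There is a representation $N$ of $C$ with $N^\Theta=0$ such that
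$c_{top}(N)\cdot A^*BC$ lies in the subring of $A^*BC$ generated by the
image of $A^*BG$ and the Chern classes of the $V_\chi$.
\end{lemma}
Proof: Let $D=GL(V)/\prod GL(V_\chi)$ be the conjugacy class of the
homomorphism $\Theta\rightarrow GL(V)$. It is an iterated affine bundle over
a partial flag variety of $V$. So $A^*_GD$ is generated over $A^*BG$ by the
Chern classes of the tautological subquotients.

The scheme $\mbox{Hom}(\Theta,G)$ is closed in $\mbox{Hom}(\Theta,GL(V))$.
Its $G$-orbits are open, because $H^1(\Theta,{\mathfrak g})=0$, and
therefore they are also closed. Hence the orbit map $i:G/C\rightarrow D$ is
a closed embedding. Its normal bundle is associated to
$$N={\mathfrak{gl}}(V)/({\mathfrak{gl}}(V)^\Theta+{\mathfrak g}),$$
which has no $\Theta$-invariants. For $c\in A^*BC=A^*_G(G/C)$, the
self-intersection formula gives $c_{top}(N)\,c=i^*i_*c$. The right side lies
in the stated subring. \endproof

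Proof of Theorem \ref{t.conn}: Suppose that (a) is false. Then every element
of $A^*BG$ has the same mod $p$ cohomology class as a specialization.

Pull back the class $\phi$ of Lemma \ref{l.phi} along the projection
$C\rightarrow\Gamma$, apply Lemma \ref{l.loc}, and restrict to
$\Gamma\times\Theta$. The Chern classes of the $V_\chi$ are
specializations. So there is an $\eta\in A^*B(\Gamma\times\Theta)_{\C}$ with
\begin{equation}\label{e.eta}
\cl(c_{top}(N)\,\phi)=\cl(\spe\,\eta)
\quad\mbox{in }H^*(B\Gamma)\otimes H^*(B\Theta).
\end{equation}
By \cite[Lemma 2.12]{T2}, we can write $\eta=\sum\eta_Is^I$. Here
$\eta_I\in A^*B\Gamma_{\C}$, and the $s^I$ are monomials in the first Chern
classes of a basis of the characters of $\Theta$.

Let $r=\dim N$, and take the component of (\ref{e.eta}) in
$H^{2m}(B\Gamma)\otimes H^{2r}(B\Theta)$. This gives
$$\cl(\phi)\otimes\cl(c_r(N|_\Theta))
=\sum_{|I|=r}\cl(\spe\,\eta_I)\otimes s^I ,$$
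where each $\eta_I$ may be taken of degree $m$. Now apply $\Phi\otimes 1$,
and use Lemma \ref{l.kappa}(a). Specialization preserves $\kappa$, so the
right side becomes zero by Theorem \ref{t.main}(a). On the left side,
$\Phi(\cl\,\phi)\neq 0$. Also $\cl(c_r(N|_\Theta))$ is a product of nonzero
linear forms in a polynomial subring of $H^*(B\Theta)$, so it is nonzero.
This contradiction proves (a).

The quotient $G/[G,G]$ is a split torus. So $A^*B[G,G]$ is the quotient of
$A^*BG$ by the first Chern classes of the characters of $G$, and these are
specializations. If $\spe$ were surjective for $[G,G]$, induction on the
degree would show that it is surjective for $G$, contradicting (a). This
proves (b). \endproof

\begin{thebibliography}{FKW}
\bibitem[AH]{AH} M. Atiyah and F. Hirzebruch, Analytic cycles on complex
manifolds, Topology 1 (1962), 25--45.

\bibitem[Ax]{Ax} J. Ax, Zeros of polynomials over local fields---the Galois
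action, J. Algebra 15 (1970), 417--428.

\bibitem[Ba]{Ba} S. Baek, Integral Weyl invariants in Chow characteristic
images of spin and special Clifford groups, arXiv:2607.18188.

\bibitem[BE]{BE} S. Bloch and H. Esnault, The coniveau filtration and
non-divisibility for algebraic cycles, Math. Ann. 304 (1996), 303--314.

\bibitem[Br]{Br} D. Brokemper, On the Chow ring of the classifying space of
some Chevalley groups, arXiv:1611.07735.

\bibitem[EG1]{EG1} D. Edidin and W. Graham, Characteristic classes in the
Chow ring, J. Algebraic Geom. 6 (1997), 431--443.

\bibitem[EG2]{EG2} D. Edidin and W. Graham, Equivariant intersection
theory, Invent. Math. 131 (1998), 595--634.

\bibitem[FKW]{FKW} B. Farb, M. Kisin and J. Wolfson, Essential dimension
via prismatic cohomology, Duke Math. J. 173 (2024).

\bibitem[Fo]{Fo} J.-M. Fontaine, Le corps des p\'eriodes $p$-adiques,
Ast\'erisque 223 (1994), 59--111.

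\bibitem[FP]{FP} E. Friedlander and B. Parshall, \'Etale cohomology of
reductive groups, in Algebraic $K$-theory, Evanston 1980, Lecture Notes in
Math. 854, Springer, 1981.

\bibitem[F]{F} W. Fulton, Intersection theory, 2nd ed., Springer, 1998.

\bibitem[Hu]{Hu} R. Huber, \'Etale cohomology of rigid analytic varieties
and adic spaces, Vieweg, 1996.

\bibitem[JP]{JP} J. de Jong and M. van der Put, \'Etale cohomology of rigid
analytic spaces, Doc. Math. 1 (1996), 1--56.

\bibitem[MS]{MS} A. Merkurjev and A. Suslin, $K$-cohomology of
Severi--Brauer varieties and the norm residue homomorphism, Izv. Akad. Nauk
SSSR Ser. Mat. 46 (1982), 1011--1046.

\bibitem[Pa]{Pan} L. Pan, On locally analytic vectors of the completed
cohomology of modular curves, Forum Math. Pi 10 (2022), e7.

\bibitem[Q]{Q} D. Quillen, The spectrum of an equivariant cohomology ring
I, II, Ann. of Math. 94 (1971), 549--602.

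\bibitem[S1]{S1} P. Scholze, $p$-adic Hodge theory for rigid-analytic
varieties, Forum Math. Pi 1 (2013), e1.

\bibitem[S2]{S2} P. Scholze, On torsion in the cohomology of locally
symmetric varieties, Ann. of Math. 182 (2015), 945--1066.

\bibitem[T1]{T1} B. Totaro, The Chow ring of a classifying space, in
Algebraic $K$-theory, Proc. Sympos. Pure Math. 67, Amer. Math. Soc., 1999,
249--281.

\bibitem[T2]{T2} B. Totaro, Group cohomology and algebraic cycles,
Cambridge Univ. Press, 2014.

\bibitem[T3]{T3} B. Totaro, The motive of a classifying space, Geom. Topol.
20 (2016), 2079--2133.
\end{thebibliography}

\end{document}
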